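\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ithm}{Theorem}
\newtheorem{iques}[ithm]{Question}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\E}{\mathcal E}
\DeclareMathOperator{\ind}{ind}

\title{Singular instantons with varying holonomy parameters and Hirzebruch's inequality for smooth line arrangements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A smooth line arrangement is a collection of smoothly embedded spheres of degree one in $\CP^2$, any two of which meet transversely in a single point. The combinatorics of an arrangement of complex lines is restricted by inequalities of Hirzebruch, Langer and Panov, whose known proofs use the complex structure. We prove that these inequalities hold for every smooth line arrangement, and in particular for every symplectic one. The proof uses singular instantons with one holonomy parameter for each sphere. As the parameters grow, an instanton is created at a unique reducible and cannot disappear afterwards, so its energy cannot become negative. As an application, a smoothly realized $(n_k)$-configuration satisfies $n\geq\frac32(k^2-2k+2)$.
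\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{Background}

A basic problem about curves in $\CP^2$ is to decide which of their properties are consequences of differential topology alone. This paper concerns unions of lines. A \emph{smooth line arrangement} is a collection $\mathcal L=\{L_1,\dots,L_n\}$ of smoothly embedded oriented $2$-spheres in $\CP^2$, each homologous to a complex line, such that any two meet in exactly one point and are transverse there. We always assume $n\geq3$. Let $P$ be the set of intersection points, $r_p$ the number of spheres through $p\in P$, and $t_r$ the number of points with $r_p=r$. The arrangement is a \emph{pencil} if $t_n=1$.

For complex lines, the Bogomolov--Miyaoka--Yau inequality and its orbifold versions give the following restrictions.

\begin{ithm}[Hirzebruch \cite{H83,H86}, Langer {\cite[Proposition 11.3.1]{La}}]\label{classical}
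An arrangement of $n$ complex lines in $\CP^2$ satisfies
\begin{align}
t_2+t_3&\geq n+\sum_{r\geq5}(r-4)t_r &&\text{if } t_n=t_{n-1}=0,\label{H1}\\
t_2+\tfrac34t_3&\geq n+\sum_{r\geq5}(2r-9)t_r &&\text{if } t_n=t_{n-1}=t_{n-2}=0,\label{H2}\\
t_2+\tfrac34t_3&\geq n+\sum_{r\geq5}\Bigl(\frac{r^2}4-r\Bigr)t_r &&\text{if } t_r=0\text{ for all } r>\tfrac23n.\label{H3}
\end{align}
\end{ithm}

The form (\ref{H3}) of Langer's inequality is due to Bojanowski; see the survey \cite{Po}. Panov \cite[Theorem 1.12]{Pa} proved a weighted version by applying the Bogomolov--Gieseker inequality to a parabolic structure on the tangent bundle. De Borbon and Panov \cite{BP,BP2} extended it to hyperplane arrangements.

Topological, smooth and symplectic line arrangements were introduced by Ruberman and Starkston \cite{RS}. They showed that the Fano plane has no topological realization. They also showed that pseudoline arrangements can be complexified symplectically, so there are smooth arrangements whose combinatorics is not that of complex lines. Aceto and Golla \cite{AG} used the $G$-signature theorem and the $10/8$-theorem to obtain constraints on two special classes of arrangements, which they call odd and even. They also proved $n\geq k^2-5$ for topologically realized $(n_k)$-configurations. Aceto, McCoy and Park \cite{AMP} bounded such configurations in the smooth category, and Golla and Pokora \cite{GP} studied special classes of conic-line arrangements. The following question motivates this line of work (see \cite{AG}) and is left open by it.

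\begin{iques}\label{question}
Does Theorem \ref{classical} hold for smooth line arrangements?
\end{iques}

Already the symplectic case is of interest. Branched covers of symplectic arrangements are a possible source of counterexamples to the symplectic Bogomolov--Miyaoka--Yau inequality; compare \cite[Section 7.4.4]{BP}.

We answer Question \ref{question} affirmatively. Our tool is the theory of singular instantons of Kronheimer and Mrowka \cite{KM93,KM95}. These are anti-self-dual connections on the complement of a surface, with limiting meridian holonomy conjugate to
\[
\begin{bmatrix}e^{2\pi i\alpha}&0\\0&e^{-2\pi i\alpha}\end{bmatrix},\qquad 0<\alpha<\tfrac12 .
\]
The plan is taken from Imori's work on torus knot groups \cite{Im}. He gives up the monotone value $\alpha=\frac14$, works on orbifolds with rational holonomy parameters, and keeps track of the energy separately from the index. His theorem is first proved for a dense set of parameters and then for all of them by a limit. For us the holonomy parameters are the weights in Panov's inequality, divided by two. The value needed for (\ref{H3}) is $\alpha=\frac3{2n}$, so this freedom is what makes singular instantons applicable. We also use the neck-stretching argument at a blown-up double point from \cite[Subsection 3.5]{Im}, which goes back to Kronheimer \cite{Kr}.

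Three further ideas are borrowed. The topological type of our bundle is that of Panov's parabolic tangent bundle. The device of changing $\alpha$ until the energy would be negative comes from the genus bounds of Kronheimer and Mrowka \cite{KM95}. The count of instantons near a reducible on a manifold with $b^+=1$ is Donaldson's wall-crossing \cite{D87}. What has to be supplied is a replacement for the stability of the tangent bundle, which has no meaning for a smooth arrangement. The replacement is a classification of reducibles (Proposition \ref{walls}). It rests on the fact that two lines have only one point in common.

\subsection{Summary of results}

For $a=(a_1,\dots,a_n)\in\R^n$ and $p\in P$, put
\[
s(a)=\sum_i a_i,\qquad a_p=\sum_{i:\,p\in L_i}a_i .
\]
Let $D$ be the set of unordered pairs $\{i,j\}$ such that $L_i\cap L_j$ is a double point. Our main theorem is Panov's weighted inequality for smooth arrangements.

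\begin{thm}\label{main}
Let $\mathcal L$ be a smooth line arrangement. Suppose that $a\in[0,1]^n$ satisfies $s(a)=3$ and $a_p\leq2$ for all $p\in P$. Then
\begin{equation}\label{mainineq}
\sum_{p:\,r_p\geq3}a_p^2+4\sum_{\{i,j\}\in D}a_ia_j\geq12 .
\end{equation}
\end{thm}

In the language of \cite{BP}, the Hirzebruch quadratic form of $\mathcal L$ is non-positive on the matroid polytope. The inequality is sharp. Equality holds, with equal weights, for the arrangements $(x^m-y^m)(y^m-z^m)(z^m-x^m)=0$ with $m\geq2$.

\begin{thm}\label{hirz}
The inequalities {\rm(\ref{H1})}, {\rm(\ref{H2})} and {\rm(\ref{H3})} hold, under the same hypotheses on the $t_r$, for every smooth line arrangement.
\end{thm}

In particular, a smooth arrangement which is not a pencil has a double point or a triple point. Other standard consequences of Theorem \ref{classical} carry over as well. We record two of them.

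\begin{cor}\label{config}
Let $\mathcal L$ be a smooth line arrangement which is not a pencil.
\begin{enumerate}
\item[\rm(i)] Some sphere of $\mathcal L$ contains at least $\frac n3+1$ points of $P$.
\item[\rm(ii)] Let $k\geq2$, and suppose that every sphere contains $k$ points of multiplicity at least $k$, as in a realization of an $(n_k)$-configuration. Then $n\geq\frac32(k^2-2k+2)$.
\end{enumerate}
\end{cor}

For straight lines, these deductions from Langer's inequality appear in \cite{Han} and \cite[Appendix A]{AMP}. For $k=4$, the bound for smooth configurations is already contained in \cite{AMP}.

Theorem \ref{main} is obtained from a statement about rational parameters. Let $m_i+1$ be the number of points of $P$ on $L_i$, and put
\begin{equation}\label{Edef}
\E(a)=3-2s(a)+\sum_i m_ia_i^2 .
\end{equation}

\begin{dfn}
A vector $a\in(0,1)^n$ is \emph{admissible} if $1<s(a)<3$ and $2a_p<s(a)+1$ for all $p\in P$. It is \emph{generic} if it is rational and $\sum_i c_ia_i\notin\Z$ for every non-zero $c\in\Z^n$ with $\max_i|c_i|\leq n^2$.
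\end{dfn}

\begin{thm}\label{energythm}
Let $a$ be admissible and generic. For suitable orbifold metrics, a blow-up of $\CP^2$ carries a singular instanton of energy $\frac14\E(a)$, with holonomy parameter $\frac12a_i$ along the proper transform of $L_i$. Moreover,
\begin{equation}\label{refined}
\E(a)\geq\sum_{\{i,j\}\in D}(a_i-a_j)^2 .
\end{equation}
\end{thm}

\begin{rmk}
The proofs use only that the ambient manifold is smooth, closed and simply connected with intersection form $\langle1\rangle$. They therefore apply in any homotopy $\CP^2$. They do not apply to locally flat arrangements.
\end{rmk}

\subsection{Outline of the paper}

Section \ref{background} sets up the blown-up pair and states the results from singular gauge theory that we use. In Section \ref{extended} we move the holonomy parameters along a ray and produce the instanton of Theorem \ref{energythm}. Section \ref{double} proves (\ref{refined}). The limiting argument and the proofs of Theorem \ref{main}, Theorem \ref{hirz} and Corollary \ref{config} are in Section \ref{applications}. The appendix contains an elementary count for arrangements with a point of very high multiplicity.

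\section{Background on singular instantons}\label{background}

\subsection{The blown-up pair}

\begin{lem}
After modifying the spheres in small balls around the points of $P$, without changing their incidences, we may assume that near each $p\in P$ they are complex lines in an oriented chart $\C^2$.
\end{lem}

\begin{proof}
In a chart centered at $p$, each sheet is the graph over its tangent plane of a function with vanishing $1$-jet. Cut this function off near $p$. Each sheet stays in a thin cone around its tangent plane, so no intersections are created, and the sheets are now linear near $p$.

All intersections are positive, since $L_i\cdot L_j=1$. After an orientation-preserving linear change of coordinates, one plane is $\{0\}\times\C$ with its complex orientation. The others are graphs $z\mapsto u_iz+v_i\bar z$, oriented by $z$, with $|u_i-u_j|>|v_i-v_j|$. Scaling all $v_i$ to zero preserves these inequalities. This gives an isotopy from the link of $p$ to a link of complex lines. Insert the isotopy in a spherical shell and fill the inner ball with those lines.
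\end{proof}

The normal bundle of $L_1$ has Euler number one. Choose a small section with a single transverse zero, lying outside $P$. Its graph $L_0$ misses $P$ and meets each of $L_1,\dots,L_n$ transversely in one point. Blow up all points of $P$, and one point of $L_0\setminus\bigcup_{i\geq1} L_i$. Call the result $X$. It is simply connected with $b^+(X)=1$.

We identify homology and cohomology by Poincar\'e duality. The group $H^2(X;\Z)$ has the orthogonal basis $h,e_0,e_p$ $(p\in P)$, with $h^2=1$ and $e_0^2=e_p^2=-1$. The proper transforms of $L_i$ and $L_0$ are spheres
\[
S_i=h-\sum_{p\in L_i}e_p,\qquad F=h-e_0 .
\]
The $S_i$ are disjoint and $S_i^2=-m_i$. The sphere $F$ has square zero and meets each $S_i$ transversely in one point. Put $S=S_1\cup\dots\cup S_n$.

\subsection{The moduli spaces}

Let $E\to X$ be a $U(2)$-bundle with $c_1(E)=h$, together with a splitting into two line bundles near each $S_i$. The adjoint bundle is then $\underline\R\oplus K_i$ near $S_i$, for a complex line bundle $K_i$. The \emph{type} of these data is $\tau=(k;d_1,\dots,d_n)$, where
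\[
k=-\tfrac14p_1(\mathfrak g_E)[X],\qquad d_i=\deg K_i|_{S_i}.
\]
Each $d_i$ is odd, and $l_i=-\frac12d_i$ is the monopole number on $S_i$.

For $b\in(0,1)^n$ we consider singular connections with a fixed smooth determinant and with holonomy parameter $\alpha_i=\frac12b_i$ along $S_i$, modulo determinant-one gauge transformations. We call $b$ the \emph{parameter} of the connection. The adjoint holonomy around a small meridian of $S_i$ tends to a rotation through $2\pi b_i$. The words flat, anti-self-dual and holonomy refer to the adjoint connection. A connection is \emph{reducible} if its stabilizer is $U(1)$, that is, if its holonomy lies in a subgroup $SO(2)$.

Give $X$ an orbifold metric with cone angle $2\pi/\nu$ along $S$. We write $M^b_\tau$ for the moduli space of instantons of type $\tau$ and parameter $b$. If $J\subset(0,1)^n$ is a compact line segment, the \emph{extended moduli space} is $\widehat M_\tau=\bigcup_{b\in J}M^b_\tau$.

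\begin{prp}[Kronheimer--Mrowka]\label{KM}
Fix $J$ and $\Lambda>0$. For all sufficiently large $\nu$, the following hold for instantons with parameter in $J$ and energy $\kappa\leq\frac14\Lambda$.
\begin{enumerate}
\item[\rm(i)] The energy is a non-negative multiple of the squared $L^2$-norm of the curvature. It and the formal dimension of $M^b_\tau$ are given by
\begin{align}
\kappa&=k+\sum_i(2\alpha_il_i-\alpha_i^2S_i^2)=\tfrac14\Bigl(4k-2\sum_ib_id_i+\sum_im_ib_i^2\Bigr),\label{energy}\\
\dim\tau&=8k+4\sum_il_i-3(1+b^+(X))+\chi(S)=8k-2\sum_id_i-6+2n .\label{index}
\end{align}
\item[\rm(ii)] The anti-self-duality equations form a smooth family of Fredholm problems over $J$. In particular, each point of $\widehat M_\tau$ has a Kuranishi model, equivariant under its stabilizer.
\item[\rm(iii)] Let $U\subset X\setminus S$ be a ball. For a residual set of perturbations of the metric supported in $U$, every $\widehat M_\tau$ is regular, of dimension $\dim\tau+1$, at all non-flat connections whose holonomy does not lie in a subgroup $O(2)$.
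\item[\rm(iv)] A sequence in $\widehat M_\tau$ has a subsequence which converges, away from finitely many points $x$, to an element of some $\widehat M_{\tau'}$. Each $x$ carries a non-zero pair of integers $(k_x,l_x)$, with $l_x=0$ if $x\notin S$, such that
\[
k_x\geq0,\qquad k_x+l_x\geq0,\qquad k-k'=\sum_xk_x,\qquad l_i-l_i'=\sum_{x\in S_i}l_x .
\]
If there are no such points, the subsequence converges in $\widehat M_\tau$.
\end{enumerate}
\end{prp}

Parts (i)--(iii) are from \cite[Sections 2--6]{KM93}; see also \cite[Section 2]{KM95b} for the $O(2)$ exception in (iii). Part (iv) is \cite[Proposition 7.1 and Section 8]{KM93}. These are the results used in \cite{KM95} to show that the invariants defined there do not depend on $\alpha$. Disconnected surfaces and unitary bundles are treated in \cite[Section 2]{KM11}.

These references write a single holonomy parameter. The parameter enters their analysis only through the model connection in a tubular neighborhood of the surface. Since the $S_i$ have disjoint neighborhoods, the proofs apply unchanged with one parameter for each component.

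Two consequences of (iv) will be used. First, $8k_x+4l_x=4k_x+4(k_x+l_x)\geq4$, so bubbling lowers the formal dimension by at least four. Second, $k_x\geq\max(0,-l_x)$, so
\begin{equation}\label{bubble}
k-k'\geq\sum_i\max\Bigl(0,\frac{d_i-d_i'}2\Bigr).
\end{equation}

The type we study is
\[
\tau_0=(\tfrac34;1,\dots,1).
\]
For complex lines, it is the type of the pull-back of $T\CP^2\otimes\mathcal O(-1)$, with the sub-bundles given by the tangent directions of the lines. By (\ref{energy}) and (\ref{index}), $\dim\tau_0=0$, and the elements of $M^b_{\tau_0}$ have energy $\frac14\E(b)$.

\subsection{Reducibles}\label{reducibles}

A reducible connection gives a global splitting $\mathfrak g_E=\underline\R\oplus K$, with $K\cong K_i^{\epsilon_i}$ near $S_i$ for some signs $\epsilon_i$. The class $\xi=c_1(K)$ is congruent to $h$ modulo $2$. The pair $(\xi,\epsilon)$ is determined up to an overall sign, and the type of the connection is
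\begin{equation}\label{redtype}
k=-\tfrac14\xi^2,\qquad d_i=\epsilon_i\,\xi\cdot S_i .
\end{equation}
The Chern--Weil form $\phi$ of the singular connection on $K$ represents the class
\[
\eta=\xi+\sum_i\epsilon_ib_iS_i .
\]
Let $\omega$ be the class of the self-dual harmonic form, normalized by $\omega^2=1$ and $\omega\cdot h>0$. By Hodge theory, $(\xi,\epsilon)$ is realized by an instanton exactly when $\eta\cdot\omega=0$. The instanton is then unique up to gauge, and $\|\phi\|^2_{L^2}=-\eta^2=4\kappa$.

\subsection{Generic holonomy parameters}\label{generic}

From here until the end of Section \ref{double}, $a$ is admissible and generic, and $s=s(a)$. The arrangement is not a pencil, since otherwise $2s<s+1$. Hence all $m_i\geq1$. Genericity implies that the $a_i$ are distinct and different from $\frac12$. Put
\[
J=\{ta\mid\tfrac13\leq t\leq1\},\qquad\Lambda=3+\sum_im_i ,
\]
so that $\E(b)\leq\Lambda$ on $J$. Choose $\nu$ as in Proposition \ref{KM}, and such that $\nu a_i\in6\Z$ for all $i$. At the two ends of $J$, singular connections are then orbifold connections, as in \cite[Subsection 2.1]{Im}. Finally, fix $\delta\in(0,1)$ such that
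\begin{equation}\label{delta}
s<3-\delta,\qquad a_i<1-\delta,\qquad2a_p-s<1-\delta,\qquad\operatorname{dist}\Bigl(\sum_i\pm a_i,\Z\Bigr)>\delta
\end{equation}
for all $i$, all $p$ and all choices of signs. The first three inequalities remain true when $a$ is replaced by any $b\in J$.

\begin{lem}\label{noflat}
There is no flat singular connection with parameter in $J$. A singular connection with parameter in $J$ whose holonomy lies in $O(2)$ is reducible.
\end{lem}

\begin{proof}
The meridian of $S_i$ has order $m_i$ in the fundamental group of the boundary of a tubular neighborhood. A flat connection with parameter $ta$ therefore has $tm_ia_i=c_i$ for integers $1\leq c_i\leq n$. Then $c_2m_1a_1-c_1m_2a_2=0$, which contradicts genericity.

Suppose the holonomy lies in $O(2)$, and consider the induced character $H_1(X\setminus S)\to O(2)/SO(2)$. Elements of $O(2)\setminus SO(2)$ have order two, so the character kills the meridian of $S_i$ unless $ta_i=\frac12$. This happens for at most one $i$. The meridians generate $H_1(X\setminus S)$, and the punctured sphere $F\setminus S$ shows that their sum is zero. So the character is trivial.
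\end{proof}

We call a metric \emph{regular} if it satisfies the conclusion of Proposition \ref{KM}(iii). By Lemma \ref{noflat}, the extended moduli spaces of a regular metric are regular at every irreducible point.

\section{The extended moduli space}\label{extended}

\subsection{Metrics with a long neck}

Let $\check F$ be the sphere $F$ with cone points of order $\nu$ at $F\cap S$, and fix an orbifold metric of area one on it. The sphere $F$ has a neighborhood $D^2\times\check F$. We call a metric on $X$ \emph{$T$-long} if a collar of the boundary of this neighborhood is the Riemannian product
\[
[0,T]\times(\R/\Z)\times\check F .
\]
No condition is imposed outside this neck. For a closed $2$-form $\phi$, apply the Cauchy--Schwarz inequality on each copy of $\check F$ in the neck and integrate. This gives
\begin{equation}\label{neck}
T\Bigl(\int_F\phi\Bigr)^2\leq\|\phi\|_{L^2}^2 .
\end{equation}

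\begin{lem}\label{long}
There is $T>0$ such that every $T$-long metric has the following properties.
\begin{enumerate}
\item[\rm(i)] $M^{a/3}_{\tau_0}$ is empty.
\item[\rm(ii)] $T\delta^2>\Lambda$, and every reducible instanton with $4\kappa\leq\Lambda$ has $|\eta\cdot F|<\delta$.
\item[\rm(iii)] Put $\eta_t=h-2e_0+t\sum_ia_iS_i$. Then $\eta_{1/3}\cdot\omega<0<\eta_1\cdot\omega$.
\end{enumerate}
\end{lem}

\begin{proof}
We show that each property holds for all large $T$.

(i) Otherwise there are instantons of energy $\frac14\E(a/3)$ for a sequence of $T_j$-long metrics with $T_j\to\infty$. Choose a unit segment in each neck so that the energy on these segments tends to zero. Uhlenbeck's theorem on the orbifold $(0,1)\times(\R/\Z)\times\check F$ gives a flat limit, with no bubbling. Restrict it to $\check F$. Since $c_1(E)\cdot F$ is odd, its holonomy gives elements $g_i\in SU(2)$, with eigenvalues $e^{\pm\pi\sqrt{-1}\,a_i/3}$, such that
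\[
g_1\cdots g_n=-1 .
\]
In the unit sphere $SU(2)$, the distance from $1$ to $g_i$ is $\pi a_i/3$. The triangle inequality gives $\pi\leq\pi s/3$, which is false.

(ii) This follows from (\ref{neck}) and $\|\phi\|^2_{L^2}=4\kappa$.

(iii) Write $\omega=xh-x_0e_0-\sum_px_pe_p$ and $f=\omega\cdot F=x-x_0$. Then $x\geq1$, and $0<f\leq T^{-1/2}$ by (\ref{neck}). The equation $\omega^2=1$ reads $1+f^2+\sum_px_p^2=2fx$. Hence the coefficients of
\[
\frac\omega x-F=\frac fx\,e_0-\sum_p\frac{x_p}x\,e_p
\]
have sum of squares at most $2f/x\leq2T^{-1/2}$. So $\eta_t\cdot\omega/x$ tends to $\eta_t\cdot F=ts-1$, uniformly over $T$-long metrics. Since $1<s<3$, this is negative at $t=\frac13$ and positive at $t=1$.
\end{proof}

We fix such a $T$ from now on.

\subsection{The classification of reducibles}

The next proposition covers both the reducibles in $\widehat M_{\tau_0}$ and those which could appear after bubbling.

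\begin{prp}\label{walls}
Let $b\in J$, and let $(\xi,\epsilon)$ be a pair as in Subsection \ref{reducibles} with $|\eta\cdot F|<\delta$. Suppose that its type $(k';d_1',\dots,d_n')$ satisfies
\begin{equation}\label{lower}
\frac34-k'\geq\sum_i\max\Bigl(0,\frac{1-d_i'}2\Bigr).
\end{equation}
Then, up to an overall sign, $\xi=h-2e_0$ and all $\epsilon_i=1$. In particular, its type is $\tau_0$.
\end{prp}

\begin{proof}
We have $\eta\cdot F=\xi\cdot F+\sum_i\epsilon_ib_i$. The integer $\xi\cdot F$ is odd and $s(b)<3-\delta$, so $\xi\cdot F=\pm1$. Choose the overall sign so that $\xi\cdot F=-1$, and let $I=\{i\mid\epsilon_i=1\}$. Then
\begin{equation}\label{nearwall}
\sum_{i\in I}b_i-\sum_{i\notin I}b_i>1-\delta .
\end{equation}
Since each $b_i<1-\delta$, the set $I$ has at least two elements.

The class $\xi-(h-2e_0)$ is divisible by two and orthogonal to $F$. Hence
\[
\xi=h-2e_0-2jF+2\sum_{p\in P}c_pe_p
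\]
for some integers $j$ and $c_p$. Put
\[
u=j-\sum_{p\in P}c_p^2,\qquad v_i=j-\sum_{p\in L_i}c_p .
\]
Then $\xi^2=-3+4u$ and $\xi\cdot S_i=1-2v_i$. By (\ref{redtype}), the hypothesis (\ref{lower}) becomes
\begin{equation}\label{uv}
u\geq\sum_{i\in I}\max(0,v_i)+\sum_{i\notin I}\max(0,1-v_i).
\end{equation}
On the other hand,
\begin{equation}\label{vu}
v_i-u=\sum_{p\in L_i}(c_p^2-c_p)+\sum_{p\notin L_i}c_p^2\geq0 .
\end{equation}
Thus $u\geq0$ and $u\geq|I|u\geq2u$, so $u=0$. Now (\ref{uv}) and (\ref{vu}) show that
\[
I=\{i\mid v_i=0\}.
\]
For $i\in I$, equality in (\ref{vu}) means that every $c_p$ is $0$ or $1$, and that every $p$ with $c_p=1$ lies on $L_i$. Two spheres of the arrangement share only one point and $|I|\geq2$. So at most one $c_p$ is non-zero.

Suppose $c_p=1$. Then $j=1$, and $I$ consists of the spheres through $p$. In this case (\ref{nearwall}) says $2b_p-s(b)>1-\delta$, contrary to (\ref{delta}). Hence all $c_p$ vanish. It follows that $j=0$ and that all $v_i$ vanish, so $I=\{1,\dots,n\}$.
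\end{proof}

\subsection{The existence of an instanton}

\begin{prp}\label{compact}
For a regular $T$-long metric, $\widehat M_{\tau_0}$ is compact. It contains exactly one reducible $\Theta$, whose parameter is $t_*a$ with $\frac13<t_*<1$.
\end{prp}

\begin{proof}
Suppose that a sequence in $\widehat M_{\tau_0}$ bubbles, with limit $A\in\widehat M_{\tau'}$. Then $\dim\tau'+1\leq-3$, so $A$ is reducible by regularity. It satisfies $|\eta\cdot F|<\delta$ by Lemma \ref{long}(ii), and it satisfies (\ref{lower}) by (\ref{bubble}). Proposition \ref{walls} gives $\tau'=\tau_0$, a contradiction. This proves compactness.

By the same proposition, a reducible in $\widehat M_{\tau_0}$ has $\xi=h-2e_0$ and all $\epsilon_i=1$. Such a reducible exists at $ta$ exactly when $\eta_t\cdot\omega=0$. This function of $t$ is affine, and it changes sign on $[\frac13,1]$ by Lemma \ref{long}(iii).
\end{proof}

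\begin{prp}\label{existence}
For every regular $T$-long metric, $M^a_{\tau_0}$ is non-empty.
\end{prp}

\begin{proof}
Suppose that it is empty. By Lemma \ref{long}(i), $\widehat M_{\tau_0}$ then has no points over either end of $J$. So $\widehat M_{\tau_0}\setminus\{\Theta\}$ is a $1$-manifold without boundary.

The deformation complex of $\Theta$ splits according to $\underline\R\oplus K$. The first summand has $H^0=\R$, $H^1=0$ and $H^2=\R\omega$. The second summand is complex linear and has $H^0=0$. Since $\dim\tau_0=0$, it has $H^1=\C^{r+1}$ and $H^2=\C^r$ for some $r\geq0$. The Kuranishi map of the extended moduli space is therefore a germ at $(t_*,0)$ of a map
\[
\R\times\C^{r+1}\longrightarrow\R\oplus\C^r .
\]
It is equivariant for the circle $U(1)/\{\pm1\}$, which acts with weight one on the complex factors. On $\R\times\{0\}$, its first component is a non-zero multiple of $\eta_t\cdot\omega$, which has a simple zero at $t_*$. We may thus solve the first equation for $t$. A neighborhood of $\Theta$ becomes $\psi^{-1}(0)/S^1$, for an equivariant germ $\psi:\C^{r+1}\to\C^r$. By regularity, $\psi$ is transverse to zero away from the origin.

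Let $\rho>0$ be a small regular value of $|z|$ on the $1$-manifold $(\psi^{-1}(0)\setminus\{0\})/S^1$. The level set $|z|=\rho$ is the zero set of a transverse section of $\mathcal O(1)^{\oplus r}$ over $\CP^r$. It therefore has an odd number of points. Removing $\{|z|<\rho\}$ from $\widehat M_{\tau_0}$ leaves a compact $1$-manifold with an odd number of boundary points, which is impossible.
\end{proof}

\section{The energy at double points}\label{double}

Proposition \ref{existence} already gives $\E(a)\geq0$, which suffices for Theorem \ref{hirz}. For unequal weights we must show that some of the energy stays near the double points. In this section the parameter is fixed at $a$, so all connections are orbifold connections.

\subsection{The local model}

Let $p=L_i\cap L_j$ be a double point. Let $N_p$ be a tubular neighborhood of its exceptional sphere, disjoint from the neck around $F$. It meets $S$ in two fibers. The map $(z,w)\mapsto(z^\nu,w^\nu)$ lifts to the blow-up of $\C^2$. Dividing first by the diagonal subgroup of $\Z_\nu\times\Z_\nu$, we identify the interior of $N_p$ with the orbifold
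\[
\mathcal O_{\CP^1}(-\nu)/\Z_\nu ,
\]
where $\Z_\nu$ rotates the base and fixes two fibers. The boundary of $N_p$ is $Y_p=S^3/(\Z_\nu\times\Z_\nu)$, which we give the round metric. A flat connection on $Y_p$ with our meridian holonomies has stabilizer $U(1)$. It is non-degenerate, because the orbifold fundamental group is finite.

LeBrun \cite{LB} constructed a $U(2)$-invariant, scalar-flat K\"ahler, asymptotically locally Euclidean metric on $\mathcal O(-\nu)$. It descends to the quotient. After a conformal change, it converges exponentially on the end to the product metric on $\R\times Y_p$. We call the resulting Riemannian orbifold $N_p^+$.

For a finite-energy instanton $B$ on an orbifold with such ends, let $\ind B$ be the index of $-d_B^*\oplus d_B^+$ on Sobolev spaces with a small exponential decay weight. Thus $\ind B=h^1-h^0-h^+$, where $h^0$ is the dimension of the stabilizer of $B$ and $h^+$ is that of the cokernel of $d_B^+$. We use the standard theory of cylindrical ends, as in \cite[Chapters 3--5]{D02}, \cite[Section 3]{KM11} and \cite[Section 2]{Im}.

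\begin{lem}\label{local}
Let $B$ be a finite-energy instanton on $N_p^+$ or on $\R\times Y_p$, with parameters $a_i$ and $a_j$. On $N_p^+$, assume that its determinant has degree zero on $e_p$.
\begin{enumerate}
\item[\rm(i)] $\ind B\geq-1$, and equality is possible only if $B$ is reducible.
\item[\rm(ii)] If $B$ is a reducible instanton on $N_p^+$, then $4\kappa(B)\geq(a_i-a_j)^2$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Since the flat limits are non-degenerate, the cokernel of $d_B^+$ consists of the $L^2$ self-dual forms $\varphi$ with $d_B\varphi=0$. These conditions are conformally invariant. LeBrun's metric has $W^+=0$ and zero scalar curvature. The cylinder has $W^+=0$ and positive scalar curvature. Both are complete and have infinite volume. The Weitzenb\"ock formula shows that $\varphi$ is parallel, hence zero. So $\ind B\geq-h^0$. Finally $h^0\leq1$, because the meridian holonomy is non-trivial.

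(ii) The Chern--Weil form of $B$ has integral $y=x\pm a_i\pm a_j$ over the exceptional sphere, where $x$ is an even integer. Since $e_p^2=-1$, we have $4\kappa(B)=y^2$. If $x=0$, then $|y|\geq|a_i-a_j|$. If $x\neq0$, then $|y|\geq2-a_i-a_j\geq|a_i-a_j|$.
\end{proof}

\subsection{Stretching the necks}

Remove the neighborhoods $N_p$ of all double points from $X$, and attach cylindrical ends. Call the result $X^\circ$, and give it a $T$-long metric. Fix a ball $U\subset X^\circ\setminus S$ away from the neck and the ends. By the generic metrics theorem, we may perturb the metric in $U$ so that $h^+=0$ for every non-flat finite-energy instanton whose holonomy does not lie in $O(2)$.

\begin{lem}\label{mainpiece}
Every instanton $A^\circ$ on $X^\circ$ with parameter $a$ and $4\kappa\leq\Lambda$ has $\ind A^\circ\geq0$.
\end{lem}

\begin{proof}
It suffices to show that the holonomy of $A^\circ$ does not lie in $O(2)$ and that $A^\circ$ is not flat, for then $h^0=h^+=0$.

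The meridians of the $S_i$ generate $H_1(X^\circ\setminus S)$, and no $a_i$ equals $\frac12$. As in Lemma \ref{noflat}, a connection with holonomy in $O(2)$ is therefore reducible. Its Chern--Weil form would satisfy $\int_F\phi\in\Z+\sum_i\pm a_i$. It would also satisfy $|\int_F\phi|<\delta$, by (\ref{neck}) and $T\delta^2>\Lambda$. This contradicts the last condition in (\ref{delta}).

Suppose that $A^\circ$ is flat. Blow down the exceptional spheres of the double points in $X$. The image of $S_1$ is a sphere of self-intersection
\[
e=1-\#\{p\in L_1\mid r_p\geq3\},
\]
and it meets the image of $S_j$ exactly when $\{1,j\}\in D$. Consider its normal circle bundle, with the fibers over these intersection points removed. In the fundamental group of this space the meridian $\mu_1$ is central, and the product of the meridians $\mu_j$ with $\{1,j\}\in D$ is $\mu_1^{\pm e}$. The centralizer of a rotation through $2\pi a_1$ is $SO(2)$. Hence
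\[
ea_1+\sum_{j:\,\{1,j\}\in D}\pm a_j\in\Z .
\]
Genericity forces $e=0$ and an empty sum. Then $L_1$ contains just one point of $P$, so $\mathcal L$ is a pencil, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{energythm}]
The first assertion is Proposition \ref{existence}. For the second, glue each $N_p^+$ to $X^\circ$ along a neck of length $R$. The resulting metric on $X$ is $T$-long. Make it regular by a perturbation in $U$ whose size tends to zero as $R\to\infty$. Proposition \ref{existence} gives an instanton $A_R\in M^a_{\tau_0}$ for each $R$.

A subsequence converges, up to bubbling, to a broken instanton. It consists of an instanton $A^\circ$ on $X^\circ$, an instanton $A_p$ on each $N_p^+$, and a finite chain of instantons on each $\R\times Y_p$. Let $B$ run over all pieces other than $A^\circ$. There is one intermediate flat connection for each $B$, and each of these has a one-dimensional stabilizer. Additivity of the index gives
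\[
0=\dim\tau_0=\ind A^\circ+\sum_B(\ind B+1)+\sum_x(8k_x+4l_x),
\]
where $x$ runs over the bubble points. Every term on the right is non-negative, by Lemma \ref{mainpiece}, Lemma \ref{local}(i) and Proposition \ref{KM}(iv). Hence every term vanishes, and each $A_p$ is reducible. Lemma \ref{local}(ii) now gives
\[
\E(a)=4\kappa(A_R)\geq\sum_{p:\,r_p=2}4\kappa(A_p)\geq\sum_{\{i,j\}\in D}(a_i-a_j)^2 .\qedhere
\]
\end{proof}

\section{Applications to line arrangements}\label{applications}

\subsection{The weighted inequality}

\begin{proof}[Proof of Theorem \ref{main}]
The admissible vectors form an open set $\Omega$. The generic ones are its rational points outside finitely many hyperplanes, so they are dense in $\Omega$. By Theorem \ref{energythm} and continuity, (\ref{refined}) holds on the closure of $\Omega$.

Let $a$ be as in the statement, and let $\frac13<t<1$. Then $ta_i<1$, $1<s(ta)<3$ and $2ta_p\leq4t<s(ta)+1$. So $ta+(\varepsilon,\dots,\varepsilon)\in\Omega$ for small $\varepsilon>0$. Hence $a$ lies in the closure of $\Omega$ and satisfies (\ref{refined}).

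Every pair of spheres meets at exactly one point of $P$, and $L_i$ contains $m_i+1$ such points. Therefore
\[
\sum_{p\in P}a_p^2=s(a)^2+\sum_im_ia_i^2 .
\]
For $s(a)=3$ this gives $\E(a)=\sum_pa_p^2-12$. Substituting in (\ref{refined}), and using $(a_i+a_j)^2-(a_i-a_j)^2=4a_ia_j$ at the double points, we obtain (\ref{mainineq}).
\end{proof}

\subsection{Equal weights}

\begin{proof}[Proof of Theorem \ref{hirz}]
First suppose that $r_p\leq\frac23n$ for all $p$. Theorem \ref{main} with $a_i=3/n$ gives $\sum_rr^2t_r\geq\frac43n^2$. Counting pairs of spheres gives $\sum_rr(r-1)t_r=n(n-1)$. Hence
\begin{equation}\label{incidences}
\sum_rrt_r\geq\frac{n^2}3+n ,
\end{equation}
and so
\[
\sum_r\Bigl(r-\frac{r^2}4\Bigr)t_r=\frac34\sum_rrt_r-\frac{n(n-1)}4\geq n .
\]
This is (\ref{H3}). It implies (\ref{H1}) and (\ref{H2}), because
\[
\frac{r^2}4-r-(r-4)=\frac{(r-4)^2}4,\qquad\frac{r^2}4-r-(2r-9)=\frac{(r-6)^2}4 .
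\]
If some $r_p>\frac23n$, then (\ref{H1}) and (\ref{H2}) follow from Lemma \ref{high} in the appendix.
\end{proof}

\begin{proof}[Proof of Corollary \ref{config}]
(i) If all $r_p\leq\frac23n$, then (\ref{incidences}) says that the average number of points of $P$ on a sphere is at least $\frac n3+1$. Otherwise some $r_p>\frac23n$. A sphere which misses $p$ then contains at least $r_p>\frac23n\geq\frac n3+1$ points of $P$.

(ii) On a given sphere, the $k$ special points account for at least $k(k-1)$ of the other $n-1$ spheres. So it contains at most $k+n-1-k(k-1)$ points of $P$. By (i), $\frac n3+1\leq n-1-k(k-2)$, which is the claim.
\end{proof}

\section{Appendix: Points of high multiplicity}

The following count uses only the incidence axioms.

\begin{lem}\label{high}
Suppose that some point $p$ has multiplicity $r>\frac23n$, and put $c=n-r$. Then {\rm(\ref{H1})} holds if $c\geq2$, and {\rm(\ref{H2})} holds if $c\geq3$.
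\end{lem}

\begin{proof}
Write the two inequalities as $\sum_{q\in P}g(r_q)\geq n$, with $g=g_1$ or $g_2$, where
\begin{gather*}
g_1(2)=1,\qquad g_1(j)=4-j\quad(j\geq3),\\
g_2(2)=1,\qquad g_2(3)=\tfrac34,\qquad g_2(4)=0,\qquad g_2(j)=9-2j\quad(j\geq5).
\end{gather*}
Put $\gamma=1$ in the first case and $\gamma=\frac54$ in the second. Then $g$ is non-increasing, and
\begin{equation}\label{gbound}
g(j+1)\geq j-\gamma\binom j2\qquad(j\geq1).
\end{equation}
For $g_1$ and $j\geq2$, this is $(j-2)(j-3)\geq0$. For $g_2$ and $j\geq4$, it is $5j^2-29j+56\geq0$. The remaining cases are immediate.

For $q\neq p$, let $j_q\geq1$ be the number of spheres through $q$ which miss $p$. Then $\sum_{q\neq p}\binom{j_q}2=\binom c2$. If $q$ lies on a sphere through $p$, then $r_q=j_q+1$, and the sum of $j_q$ over all such $q$ is $rc$. For the other points, $r_q=j_q$ and $g(r_q)\geq g(j_q+1)\geq-\gamma\binom{j_q}2$. Summing with (\ref{gbound}), we get
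\[
\sum_{q\in P}g(r_q)-n\geq g(r)+rc-\gamma\binom c2-r-c .
\]
Now $r\geq2c+1\geq5$. For $g_1$ and $c\geq2$, the right-hand side is
\[
r(c-2)+4-c-\binom c2\geq\frac{(3c-4)(c-1)}2>0 .
\]
For $g_2$ and $c\geq3$, it is
\[
r(c-3)+9-c-\frac54\binom c2\geq\frac{11c^2-43c+48}8>0 .\qedhere
\]
\end{proof}

\end{document}
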